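\documentclass[12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The number of nodal domains of an arbitrary drum]{On the unboundedness of the number of nodal domains of planar domains with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Courant's theorem bounds the number $\nu_n$ of nodal domains of the $n$-th eigenfunction from above. In the plane there is no growing bound from below, since eigenfunctions of arbitrarily high index can have two nodal domains. T.~Hoffmann-Ostenhof conjectured that the sequence $\nu_n$ is nevertheless always unbounded. We prove this for the Dirichlet Laplacian on every bounded, finitely connected planar domain, and for every orthonormal eigenbasis. Nothing is assumed about the boundary or the billiard dynamics. We show that, along a subsequence, the number of nodal domains which reach the boundary exceeds every power of $\log n$. The proof compares the fluxes of the eigenfunctions through two parts of the boundary that face each other, and shows that even the wildest boundary has suitable facing parts at some scale.
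\end{abstract}

\maketitle

\section{Introduction}

On an interval, Sturm's theorem says that the $n$-th eigenfunction has exactly $n$ nodal domains. In higher dimensions only the upper bound $\nu_n\le n$ of Courant survives, with its asymptotic improvement by Pleijel \cite{Pl}. Stern found infinitely many eigenfunctions of the square with just two nodal domains (see \cite{BH}), and she and Lewy \cite{Le} found similar examples on the sphere. These examples are believed to be exceptional. Numerically $\nu_n$ is typically of order $n$, and its statistics reflect the shape of the domain \cite{BGS}.

Band, Berkolaiko, Raz and Smilansky \cite{BBRS} showed that on a quantum graph the deficiency $n-\nu_n$ is a Morse index. On a graph the deficiency of a generic eigenfunction is at most the first Betti number, so $\nu_n$ grows linearly. When they compare graphs with planar domains, they point out that there even the weakest lower bound is missing. This is the conjecture of T.~Hoffmann-Ostenhof that
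\begin{equation}\label{eq:conj}
\limsup_{n\to\infty}\nu_n=\infty
\end{equation}
for every domain. In this paper we prove \eqref{eq:conj} for all bounded planar domains with finitely many holes, in particular for all bounded simply connected ones.

Section~\ref{sec:setting} fixes the setting and Section~\ref{sec:known} reviews earlier work. The results are stated in Section~\ref{sec:results} and proved in Sections~\ref{sec:facing}--\ref{sec:final}. Section~\ref{sec:other} describes the cases that we do not cover. Three standard tools are quoted in the appendix.

\subsection{The setting}\label{sec:setting}

Let $\Omega\subset\R^2$ be bounded, open and connected, and put $K=\R^2\setminus\Omega$. We call $\Omega$ \emph{finitely connected} if $K$ has finitely many components. The boundary may have positive area and need not be locally connected.

Let $u_1,u_2,\dots$ be any real orthonormal basis of eigenfunctions of the Laplacian with form domain $H^1_0(\Omega)$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. The nodal domains of $u_n$ are the components of $\{u_n\ne0\}$. We write $\nu_n$ for their number and $\nu_n^\partial\le\nu_n$ for the number of those whose closure meets $\partial\Omega$. The open disc of centre $x$ and radius $r$ is $\DD(x,r)$.

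\subsection{Lower bounds for the nodal count}\label{sec:known}

Apart from explicitly solvable examples, the published proofs of unboundedness that we know rely on quantum ergodicity or on arithmetic. Ghosh, Reznikov and Sarnak \cite{GRS} counted nodal domains of Maass forms through sign changes along a line of symmetry; see \cite{JJ,Ze} for later work. Jung and Zelditch treated negatively curved surfaces with a reflection \cite{JZ1} and non-positively curved surfaces with concave boundary \cite{JZ2}. Hezari \cite{He} treated piecewise smooth ergodic billiards. In the last three cases $\nu_n\to\infty$ along a subsequence of density one. In the opposite direction, Toth and Zelditch \cite{TZ} showed that at most $O(\sqrt{\lambda_n})$ nodal lines reach an analytic boundary.

We take from \cite{GRS,JZ1,JZ2} the idea of converting sign changes along a curve into nodal domains. We also use the dyadic decomposition from the Rademacher--Menshov theorem, and the known link between exponential decay at imaginary frequency and finite propagation speed (see \cite{CS}).

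The main difficulty with a general boundary is geometric. Our estimate needs many boundary points that see each other through cones, and the part of a planar set that is visible from a given direction is hard to control \cite{ON,Or}. We get around this by using the estimate twice. The first use shows that a counterexample to \eqref{eq:conj} has no nearly flat piece of boundary facing another boundary point. This geometric property then produces enough points for the second use.

\section{The main results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded, finitely connected domain. For every orthonormal basis of Dirichlet eigenfunctions and every $m>0$,
\[
\limsup_{n\to\infty}\frac{\nu_n^\partial}{(\log n)^m}=\infty .
\]
In particular, \eqref{eq:conj} holds.
\end{theorem}

A component of $K$ that is a single point can be added to $\Omega$. This changes neither the eigenfunctions nor $\nu_n$, and it does not increase $\nu_n^\partial$. We therefore assume that there are no such components. Every boundary point is then regular, so $u_n$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$. Fix $\delta_0\in(0,1/10)$ such that the diameters and the mutual distances of the components of $K$ all exceed $10\delta_0$.

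We argue by contradiction. Since $n\le C\lambda_n$, the failure of Theorem~\ref{thm:main} gives a positive integer $m$ and a constant $C_0$ with
\begin{equation}\label{eq:H}
\nu_n^\partial\le C_0\log^m(2+\lambda_n)\qquad\text{for all }n.
\end{equation}
\emph{We assume \eqref{eq:H} until the end of Section~\ref{sec:final}.} Constants may depend on $\Omega$, $m$ and $C_0$. The next three theorems are geometric consequences of \eqref{eq:H}.

\begin{definition}
Let $e$ be a unit vector. We call $x\cdot e$ the \emph{longitudinal} and $x\cdot e^\perp$ the \emph{lateral} coordinate of $x$. For $0<\theta\le1$ put
\[
\cC(y,e,\theta)=\{y+se+he^\perp:\ |h|<\theta s\}.
\]
Let $\Pi$ be an open half-plane. A point $y\in K\cap\Pi$ is an \emph{$(e,\theta)$-tip for $\Pi$} if $\cC(y,e,\theta)\cap\Pi\subset\Omega$. Two such tips at lateral distance $w>0$ form a \emph{pair of width $w$}. A set is \emph{$w$-separated} if the lateral coordinates of any two of its points differ by at least $w$.
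\end{definition}

Neither tip of a pair lies in the cone of the other. Hence
\begin{equation}\label{eq:pair}
\text{the longitudinal distance within a pair of width $w$ is at most } w/\theta .
\end{equation}
Given Cartesian coordinates $(x_1,x_2)$ and $d>0$, write $\Pi_+=\{x_1>-d\}$ and $\Pi_-=\{x_1<d\}$.

\begin{definition}\label{def:facing}
Let $e$ make an angle at most $1/10$ with $(-1,0)$, let $\Lambda\ge2$, and let $0<w\le\min(\theta d/10,\delta_0)$. Two nonempty $w$-separated sets $Y,Y'$ \emph{face each other} if
\begin{enumerate}
\item $Y\subset\{2d\le x_1\le\Lambda d\}$ consists of $(e,\theta)$-tips for $\Pi_+$;
\item $Y'\subset\{-\Lambda d\le x_1\le-2d\}$ consists of $(-e,\theta)$-tips for $\Pi_-$;
\item the lateral coordinates of $Y\cup Y'$ lie in an interval of length $\theta d/10$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:facing}
Assume \eqref{eq:H}. There are an absolute constant $N$ and a constant $C=C(\Lambda)$ such that any two facing sets satisfy
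\[
|Y|\,|Y'|\le C\,\theta^{-N}\,\frac dw\,\log^{2m+4}\frac1w .
\]
\end{theorem}

\begin{remark}
Two smooth arcs that face each other carry sets with $|Y|\,|Y'|$ of order $(d/w)^2$, so for them the proof ends here. The rest of the argument deals with boundaries that contain no such arcs.
\end{remark}

\begin{definition}
An \emph{$\eta$-flat triangle of height $H$} is an open right isosceles triangle contained in $\Omega$, with hypotenuse of length $2H$, such that the vertex at the right angle lies in $K$ and every point of the hypotenuse is within $\eta H$ of $K$.
\end{definition}

\begin{theorem}\label{thm:flat}
Assume \eqref{eq:H}. For every $\gamma>0$ there is $\eta_0>0$ such that no $\eta$-flat triangle has $\eta<\eta_0$ and $\eta^\gamma\le H\le\delta_0$.
\end{theorem}

The absence of flat triangles makes tips multiply at a nearly maximal rate, while their cones narrow only by a constant factor at each step.

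\begin{theorem}\label{thm:branch}
Assume \eqref{eq:H}. Fix $\gamma,d>0$ and an integer $j\ge1$, and let $R$ be a sufficiently large integer. Let $(a,b)$ be a pair of $(e,\theta)$-tips for $\Pi$, of width $w$, where
\[
\theta\le R^{-3},\qquad R^{-\gamma}\le w\le\theta/R,\qquad \operatorname{dist}(a,\partial\Pi)\ge d .
\]
Then there are at least $R^{0.9j}$ pairs of $(e,400^{-j}\theta)$-tips for $\Pi$ with the following properties.
\begin{enumerate}
\item Their widths lie between $wR^{-j}$ and $wR^{-0.9j}$.
\item Their first points are distinct and $wR^{-j}$-separated.
\item They lie within distance $20w/\theta$, and lateral distance $4w$, of $a$.
\end{enumerate}
\end{theorem}

\section{Facing sets: proof of Theorem~\ref{thm:facing}}\label{sec:facing}

Put
\[
\rho=w/10,\qquad \delta=\theta w/100,\qquad k=1/\delta .
\]
Then $\rho=10\delta/\theta$ and $kd\ge1000\,\theta^{-2}$. If $kd$ is bounded, so are $|Y|$ and $|Y'|$. We may therefore assume that $kd$ is large.

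\subsection{Moving the tips}

We first gain some room on one side of each tip. For $z\in Y$ and $\sigma\ge0$ let
\[
V_\sigma=\{z+(\sigma+s)e+he^\perp:\ s>0,\ |h|<\rho+\theta s/2\}.
\]
The points of $\overline{V_0}$ outside $\cC(z,e,\theta)$ have $s\le2\rho/\theta\le d/50$ and $|h|\le2\rho$. So $K\cap\Pi_+\cap\overline{V_0}$ is compact, and it contains $z$. Take the largest $\sigma$ for which $\overline{V_\sigma}$ contains a point $y$ of this set. Then $V_\sigma\cap\Pi_+\subset\Omega$. For a suitable choice of $n_y=\pm e^\perp$, the set
\[
W_y=\{y+se+hn_y:\ s>0,\ -\theta s/2<h<\rho+\theta s/2\}
\]
lies in $V_\sigma$, so that $W_y\cap\Pi_+\subset\Omega$.

Replace each $z$ by the corresponding $y$, and do the same for $Y'$ with $-e$ and $\Pi_-$. We keep the names $Y,Y'$. The new sets are $w/2$-separated, and their lateral coordinates lie in an interval of length $0.14\,\theta d$. For $y\in Y$ and $y'\in Y'$ we have $3.5d\le|y-y'|\le3\Lambda d$ and
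\begin{equation}\label{eq:WW}
W_y\cap W_{y'}\subset\Omega .
\end{equation}
At the cost of a constant factor in $|Y|\,|Y'|$, we assume that each of $Y,Y'$ lies in a single component of $K$.

\subsection{The flux near a tip}

Let $X$ be Brownian motion with generator $\Delta$. Write $\zeta_U$ for its exit time from $U$, and $\zeta=\zeta_\Omega$. For $y\in Y\cup Y'$, let $U_y$ be the component of $\Omega\cap\DD(y,\delta)$ that contains $W_y\cap\DD(y,\delta)$. Let $\cA_y$ be the event that $X_t\in U_y$ for all $t<\zeta$ close enough to $\zeta$. For $\kappa\ge0$ define
\[
v_y^\kappa(x)=\EE_x\big[e^{-\kappa^2\zeta};\cA_y\big],\qquad
F_n(y)=\lambda_n\langle v_y^0,u_n\rangle .
\]
For a smooth boundary, $F_n(y)$ is the integral of the inward normal derivative of $u_n$ over the part of the boundary adjacent to $U_y$.

The Markov property gives $v_y^\kappa=v_y^0-\kappa^2(-\Delta+\kappa^2)^{-1}v_y^0$. Therefore
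\begin{equation}\label{eq:coef}
\langle v_y^\kappa,u_n\rangle=\frac{F_n(y)}{\lambda_n+\kappa^2}.
\end{equation}
On $\cA_y$ the path reaches $\DD(y,\delta)$. Projecting it on the line through $x$ and $y$, we get
\begin{equation}\label{eq:decay}
0\le v_y^\kappa(x)\le e^{-\kappa(|x-y|-\delta)} .
\end{equation}
Order $Y$ by the lateral coordinate.

\begin{lemma}\label{lem:signs}
A subsequence of $(F_n(y))_{y\in Y}$ with nonzero terms of alternating sign has at most $2\nu_n^\partial$ terms. The same holds for $Y'$.
\end{lemma}

\begin{proof}
Write $u=u_n$ and $\lambda=\lambda_n$. Let $U$ be $\Omega$ or a nodal domain of $u$, and let $G_U$ be its Green operator. Since $u$ vanishes on $\partial U$, we have $u=\lambda G_Uu$ in $U$. Let $\cB$ be an event that is unaffected by deleting an initial piece of the path of duration less than $\zeta_U$. By the Markov property, $G_U$ maps $\PP_x(\cB,\zeta_U\le\varepsilon)$ to $\EE_x[\min(\zeta_U,\varepsilon);\cB]$. As $G_U$ is symmetric,
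\begin{equation}\label{eq:eps}
\frac1\varepsilon\int_Uu(x)\,\PP_x(\cB,\zeta_U\le\varepsilon)\,dx
=\lambda\int_Uu(x)\,\EE_x\big[\min(\zeta_U/\varepsilon,1);\cB\big]\,dx .
\end{equation}

For $U=\Omega$ and $\cB=\cA_y$, the right side tends to $F_n(y)$ as $\varepsilon\to0$. Split the left side over the finitely many nodal domains $D$, and in each of them separate the paths with $\zeta_D=\zeta$ from those with $\zeta_D<\zeta$. To the first group apply \eqref{eq:eps} with $U=D$ and $\cB=\cA_y\cap\{\zeta_D=\zeta\}$. For the second group, \eqref{eq:eps} with $\cB=\{0<\zeta-\zeta_D\le\varepsilon\}$ bounds the contribution by $\lambda\int_D|u|\,\PP_x(0<\zeta-\zeta_D\le\varepsilon)\,dx$, which tends to zero. Thus
\[
F_n(y)=\lambda\sum_D\int_Du(x)\,\PP_x(\cA_y,\ \zeta_D=\zeta)\,dx .
\]

Let $E$ be the component of $K$ containing $Y$, with $\infty$ added if it is unbounded. Suppose that $F_n$ alternates in sign at $y_1<\dots<y_l$. By the last formula, for each $i$ there are a nodal domain $D_i$, with the sign of $F_n(y_i)$, and a path in $D_i\cap U_{y_i}$ that converges to a point of $E$.

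Take a segment $\Sigma\subset\Omega$ which is perpendicular to $e$, meets $\{x_1=0\}$ and spans the lateral coordinates of $Y$. Join $\Sigma$ to the $i$-th path, first along the line $y_i+\R e$ and then inside $U_{y_i}$. The complement of $E$ in the sphere is a simply connected domain, hence a topological plane. After erasing loops we have $l$ disjoint proper rays in this plane, all leaving $\Sigma$ on the same side. Their cyclic order at infinity is therefore the order of the indices. The tail of the $i$-th ray lies in $D_i$.

If $D_{i_1}=D_{i_3}\ne D_{i_2}=D_{i_4}$ for some $i_1<i_2<i_3<i_4$, we obtain two disjoint proper lines with interlaced ends. This contradicts the Jordan curve theorem. So the word $D_1\cdots D_l$ has no such pattern, and its adjacent letters differ. A word of this kind in $\nu$ letters has length at most $2\nu-1$ (the simplest Davenport--Schinzel bound).
\end{proof}

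Put
\[
f_n(y)=\langle v_y^k,u_n\rangle,\qquad \omega_n=k(\lambda_n+k^2)^{-1/2}.
\]

\begin{lemma}\label{lem:upper}
We have
\[
\sum_n\omega_n\Big(\sum_{y\in Y}|f_n(y)|\Big)^2\le C\delta^2|Y|\log^{m+2}k,
\]
and the same holds for $Y'$.
\end{lemma}

\begin{proof}
For $I\subset Y$ let $f_n(I)=\sum_{y\in I}f_n(y)$. By Parseval's identity, \eqref{eq:decay} and the separation of $Y$,
\begin{equation}\label{eq:bessel}
\sum_nf_n(I)^2=\Big\|\sum_{y\in I}v_y^k\Big\|^2\le C\delta^2\sum_{y,z\in I}e^{-k|y-z|/2}\le C\delta^2|I| .
\end{equation}
Number the points of $Y$ in order. Since $|Y|\le Ck$, the dyadic blocks of indices form at most $C\log k$ generations. By \eqref{eq:coef} and Lemma~\ref{lem:signs}, $Y$ splits into at most $2\nu_n^\partial$ blocks on which $f_n$ does not change sign. Each of them is a disjoint union of at most $C\log k$ dyadic blocks. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_{y\in Y}|f_n(y)|\Big)^2\le C\,\nu_n^\partial\log k\sum_{I\text{ dyadic}}f_n(I)^2 .
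\]
Now \eqref{eq:H} gives $\omega_n\nu_n^\partial\le C\log^mk$. Sum over $n$ and apply \eqref{eq:bessel} to each generation.
\end{proof}

\subsection{Correlation between facing tips}

Fix $y\in Y$ and $y'\in Y'$, and let $r=|y-y'|$.

\begin{lemma}\label{lem:bridge}
There are absolute constants $c,N_0>0$ such that
\[
\langle v_y^k,v_{y'}^k\rangle\ge c\,\theta^{N_0}\delta^2(kr)^{1/2}e^{-kr}.
\]
\end{lemma}

\begin{proof}
Rescale so that $\delta=1$. Then $\rho=10/\theta$ and $r\ge3000\,\theta^{-2}$. Let $O_y\subset U_y$ be the closed disc of radius $1/20$ about $y+(e+n_y)/2$. Define $O_{y'}$ likewise, with $-e$.

From any point of $O_y$, with probability at least $c$, Brownian motion closes a loop around $y$ before time $1$ without leaving $\DD(y,1)$. Such a loop meets the component of $K$ through $y$. Hence $v_y^1\ge c$ on $O_y$. By the strong Markov property at the hitting time of $O_y$, it follows that $v_y^1\ge c\,(-\Delta+1)^{-1}\mathbf 1_{O_y}$. Writing $p^\Omega_T$ for the Dirichlet heat kernel, we obtain
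\[
\langle v_y^1,v_{y'}^1\rangle\ge c\int_{O_y}\int_{O_{y'}}\int_{r/2}^{r/2+\sqrt r}Te^{-T}p_T^\Omega(x,x')\,dT\,dx'\,dx .
\]
In this range the free heat kernel $p_T$ satisfies $Te^{-T}p_T(x,x')\ge ce^{-r}$. It remains to show that the Brownian bridge
\[
X_t=x+\frac tT(x'-x)+\xi_t,\qquad 0\le t\le T,
\]
stays in $\Omega$ with probability at least $c\,\theta^{N_0}$.

Let $\alpha=1/100$ and
\[
\psi(t)=\alpha\big(\sqrt{1+t}+\theta t\big),\qquad
\varphi(t)=\alpha\big(\sqrt{1+t}-1-\theta t\big)_+ .
\]
The function $\varphi$ vanishes at $0$ and for $t\ge\theta^{-2}$. Moreover
\[
\varphi\le\alpha/\theta,\qquad \psi(t)\le\varphi(t)+\alpha+2\alpha\theta t,\qquad \int\varphi'^2\le C\log(2/\theta).
\]
Consider the event
\begin{equation}\label{eq:tube}
\big|\xi_t-\varphi(t)n_y-\varphi(T-t)n_{y'}\big|\le\min\big(\psi(t),\psi(T-t)\big)\quad\text{for all }t .
\end{equation}

Let $\Xi$ be a Brownian motion from the origin. By Theorem~\ref{thm:gauss}(1),
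\[
\PP\big(|\Xi_t|\le\psi(t)/2\ \text{for all } t\big)\ge
\PP\Big(\sup_{t\le1}|\Xi_t|\le\frac\alpha2\Big)\prod_{i\ge0}\PP\Big(\sup_{t\le2^{i+1}}|\Xi_t|\le\frac{\psi(2^i)}2\Big).
\]
Each factor is bounded below by an absolute constant, and so is the product of all factors with $2^i\ge\theta^{-2}$. The right side is therefore at least $c\,\theta^C$. Since $\psi$ is concave and positive, on this event the bridge $\xi_t=\Xi_t-(t/T)\Xi_T$ satisfies $|\xi_t|\le\psi(t)$. By time reversal and both parts of Theorem~\ref{thm:gauss}, the event \eqref{eq:tube} has probability at least $c\,\theta^{N_0}$.

Assume \eqref{eq:tube}. Write $X_t=y+se+hn_y$ and $\sigma=(t/T)|x'-x|$, so that $t\le\sigma$. The lateral component of $x'-x$ is at most $\theta|x'-x|/20$. Also $\varphi(T-t)\le\alpha\theta\sigma$, because it vanishes unless $t\ge\theta^{-2}$. Hence
\[
s\ge0.45+0.99\sigma-\psi(t)\ge0.4(1+\sigma),\qquad
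-0.08\,\theta\sigma\le h\le1/\theta+0.08\,\theta\sigma .
\]
Thus $X_t\in W_y$. In the same way $X_t\in W_{y'}$, and \eqref{eq:WW} completes the proof.
\end{proof}

The inner product in Lemma~\ref{lem:bridge} is exponentially small. The next lemma shows that this smallness comes from cancellation in its eigenfunction expansion.

\begin{lemma}\label{lem:lower}
If $kd$ is large enough, then
\[
\sum_n\omega_n|f_n(y)f_n(y')|\ge c\,\theta^{N_0}\delta^2(kr)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $a_n=f_n(y)f_n(y')$. By \eqref{eq:bessel}, $\sum|a_n|\le C\delta^2$. Let $q_n(t)$, $t\ge0$, be the function with Laplace transform
\[
M_n(\kappa)=\frac{k\kappa\,(\lambda_n+k^2)}{(\kappa+k)^3(\lambda_n+\kappa^2)} .
\]
The residues of $M_n$ at $\pm i\sqrt{\lambda_n}$ have modulus $\omega_n/2$, and $|M_n|\le C/k$ on the circle $|\kappa+k|=k/2$. Therefore $|q_n(t)|\le\omega_n+Ce^{-kt/2}$. It follows that
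\[
g(t)=\sum_na_n\,(q_n*q_n)(t)
\]
is continuous, and that
\begin{equation}\label{eq:g}
|g(t)|\le Ct\sum_n|a_n|\big(\omega_n+e^{-kt/2}\big).
\end{equation}
By \eqref{eq:coef} and Parseval's identity, for $\kappa>0$,
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-\kappa t}g(t)\,dt=\sum_na_nM_n(\kappa)^2=\frac{k^2\kappa^2}{(\kappa+k)^6}\,\langle v_y^\kappa,v_{y'}^\kappa\rangle .
\end{equation}
By \eqref{eq:decay} this is $O(e^{-\kappa(r-2\delta)})$ as $\kappa\to\infty$. Lemma~\ref{lem:laplace} shows that $g=0$ on $[0,r-2\delta]$.

Now put $\kappa=k$ in \eqref{eq:laplace}. Lemma~\ref{lem:bridge} and \eqref{eq:g} give
\[
c\,k^{-2}\theta^{N_0}\delta^2(kr)^{1/2}e^{-kr}\le\frac{Cr}{k}\,e^{-kr}\Big(\sum_n\omega_n|a_n|+\delta^2e^{-kr/2}\Big).
\]
Since $\theta\ge(kr)^{-1/2}$, the last term can be absorbed into the left side when $kr$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:facing}]
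Sum Lemma~\ref{lem:lower} over $y$ and $y'$, and apply the Cauchy--Schwarz inequality and Lemma~\ref{lem:upper}. This gives
\[
c\,\theta^{N_0}\delta^2(kd)^{-1/2}|Y|\,|Y'|\le C\delta^2\big(|Y|\,|Y'|\big)^{1/2}\log^{m+2}k .
\]
As $k=100/(\theta w)$, the theorem follows with $N=2N_0+2$.
\end{proof}

\section{Flat triangles: proof of Theorem~\ref{thm:flat}}\label{sec:flat}

\subsection{Finding tips}

\begin{lemma}\label{lem:extreme}
Let $z\in K\cap\Pi$, and suppose that $K\cap\Pi\cap\overline{\cC(z,e,\theta)}$ is compact. Then this set contains an $(e,\theta)$-tip for $\Pi$.
\end{lemma}

\begin{proof}
Take a point $y$ of the set with $y\cdot e$ maximal, and note that $\cC(y,e,\theta)\subset\cC(z,e,\theta)$.
\end{proof}

A tip need not have neighbours that are tips in the same direction, as the end of a slit shows. It does have them if we may choose between two directions.

\begin{lemma}\label{lem:tilt}
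Let the unit vectors $e_1,e_2$ make an angle $\tau\in(0,1]$, and let $p$ be both an $(e_1,\tau)$-tip and an $(e_2,\tau)$-tip for $\Pi$. Let $0<s\le\delta_0$ and $\overline{\DD(p,6s/\tau)}\subset\Pi$. Then, for $i=1$ or $i=2$, there is a pair $(p,q)$ of $(e_i,\tau^2/24)$-tips for $\Pi$, of width between $\tau s/6$ and $2s$, with $|q-p|\le6s/\tau$.
\end{lemma}

\begin{proof}
The component of $K$ through $p$ contains a point $z$ with $|z-p|=s$. For one of the two directions $e_i$, the lateral distance from $z$ to $p$ is at least $s\sin(\tau/2)\ge\tau s/3$. The points of $\overline{\cC(z,e_i,\tau^2/24)}$ at longitudinal distance more than $4s/\tau$ from $z$ lie in $\cC(p,e_i,\tau)$. So Lemma~\ref{lem:extreme} gives a tip $q$ whose longitudinal distance from $z$ is at most $4s/\tau$ and whose lateral distance from $z$ is at most $\tau s/6$.
\end{proof}

Any $(e,\theta)$-tip satisfies the hypothesis on $p$ with $\tau=\theta/4$, where $e_1,e_2$ are obtained by rotating $e$ through $\pm\tau/2$. We call this use of the lemma a \emph{step of size $s$}.

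\subsection{Tips near the vertex and along the hypotenuse}

Suppose that an $\eta$-flat triangle exists, with $\eta$ small and $\eta^\gamma\le H\le\delta_0$. Put $d=H/6$, and choose coordinates in which the triangle is
\[
\{-3d<x_1<3d-|x_2|\}.
\]
Its vertex $p=(3d,0)$ is a $((-1,0),1/25)$-tip for $\Pi_+$. Let $M=2m+5$ and define
\[
\theta_0=1/25,\qquad \tau_i=\theta_{i-1}/4,\qquad \theta_i=\tau_i^2/24\qquad(1\le i\le M).
\]
Put $\theta=\theta_M$. Let $Q$ be a large constant, depending only on $M$, and let $J\ge1$ be an integer.

Starting from $p$, make $M$ successive steps, each from the new tip produced by the previous one. The $i$-th step has size $Q^{-l_i}d$, where $l_i$ is any integer in $((i-1)J,iJ]$. There are $J^M$ sequences $(l_i)$, and we make the same choices as long as two sequences agree. For large $Q$, each sequence ends at a tip of aperture $\theta$ within $\theta d/20$ of $p$.

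Suppose that two sequences first differ at $l_i<l_i'$. In its $i$-th step the first one moves by at least $\tau_MQ^{-l_i}d/6$. All the other moves of both sequences from that step on add up to at most $12MQ^{-l_i-1}d/\tau_M$. For large $Q$ the two endpoints are therefore at distance at least $\tau_MQ^{-MJ}d/12$.

There are at most $2^M$ final directions, all within $1/100$ of $(-1,0)$. So one direction $e$ is shared by a set $Y$ of at least $(J/2)^M$ endpoints. By \eqref{eq:pair}, $Y$ is $cQ^{-MJ}d$-separated. Put $w=\eta H$ and $J=\lfloor c'\log(1/\eta)\rfloor$ with a small constant $c'>0$. Then $Y$ is $w$-separated and
\[
|Y|\ge c\log^M(1/\eta).
\]

Now let $x$ be a point of the hypotenuse whose lateral distance from $p$ is at most $\theta d/40$. Take $z\in K$ with $|z-x|\le w$. The points of $\overline{\cC(z,-e,\theta)}\cap\Pi_-$ at longitudinal distance more than $2w$ from $z$ lie in the triangle. By Lemma~\ref{lem:extreme} there is a $(-e,\theta)$-tip for $\Pi_-$ within $4w$ of $x$. Taking points $x$ at lateral spacing $10w$, we get a $w$-separated set $Y'$ of such tips with $|Y'|\ge c/\eta$.

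The sets $Y$ and $Y'$ face each other, with $\Lambda=4$. Since $w\ge\eta^{\gamma+1}$, Theorem~\ref{thm:facing} gives
\[
c\,\eta^{-1}\log^{2m+5}(1/\eta)\le C\eta^{-1}\log^{2m+4}(1/\eta).
\]
This is false for small $\eta$, and Theorem~\ref{thm:flat} is proved.

\section{Multiplying the tips: proof of Theorem~\ref{thm:branch}}\label{sec:branch}

The main step is the following.

\begin{lemma}\label{lem:onestep}
Under the assumptions of Theorem~\ref{thm:branch}, there is a $w/R$-separated set of at least $R^{0.98}$ points which are $(e,\theta/400)$-tips for $\Pi$. They lie within distance $10w/\theta$, and lateral distance $3w$, of $a$.
\end{lemma}

The proof occupies the next three subsections. We sweep a segment across the pair and record which parts of it have met $K$. A part that meets $K$ well away from all earlier contacts produces a tip. Theorem~\ref{thm:flat} will show that the contacts can be covered economically by three intervals, and this forces many of them to be of that kind.

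\subsection{The sweep}

Take $w/R$ as the unit of length. Use coordinates $(t,h)$ in which $e=(-1,0)$, $a=(t_a,0)$ and $b=(t_b,R)$, and think of $t$ as time. Put
\[
\eta=R^{-1/100},\qquad A=100/\theta,\qquad t_0=t_a-3R/\theta,\qquad n_*=\lceil R/25\rceil+1 .
\]
The \emph{cells} are the intervals $[i-\frac12,i+\frac12]$ for integers $-R\le i\le2R$. We identify a cell with its index. Let $B(t)$ be the set of cells $I$ such that $K$ meets $[t_0,t]\times I$. The set $B(t_0)$ is empty because of the cone of $a$. By \eqref{eq:pair}, $B(t)$ contains $0$ and $R$ once $t\ge t_0+(n_*-1)A$. The rectangle swept up to time $t_0+n_*A$ has diameter at most $6w/\theta<\delta_0$ in the original units.

A \emph{run} of a set of cells is a maximal block of consecutive cells in it. A run is \emph{interior} if it contains neither $-R$ nor $2R$.

The set $B(t)$ changes at most $3R+1$ times, and $A\ge R^3$. So for each $1\le n\le n_*$ we can choose $s_n$ with
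\[
[s_n-8R,s_n]\subset[t_0+(n-1)A,\ t_0+nA],\qquad B(s_n-8R)=B(s_n).
\]
Write $B_n=B(s_n)$.

\begin{lemma}\label{lem:gap}
If two consecutive interior runs $P,P'$ of $B_n$ are separated by $g$ cells, then $g<\eta^{-1}\min(|P|,|P'|)$.
\end{lemma}

\begin{proof}
Regard $P$ and $P'$ as intervals, and let $s_n-8R\le t\le s_n$. The rectangle $[t_0,t]\times P$ contains a point of $K$, and its left, top and bottom sides lie in $\Omega$. It is too small to contain a component of $K$. So $K$ meets $\{t\}\times P$, and likewise $\{t\}\times P'$.

By symmetry it suffices to prove $g<|P|/\eta$ when $P$ lies below $P'$. Let $h_0$ be the upper end of $P$, and let $t_1=s_n-4R$. Choose $p=(t_p,h_p)$ to minimise $|t-t_1|+h-h_0$ over $K\cap\{h\ge h_0\}$. The minimum is at most $4R$, because $K$ meets $\{t_1\}\times P'$. The cells between $P$ and $P'$ are not in $B_n$, so $H=h_p-h_0\ge g$.

By minimality, the triangle $\{h_0<h<h_p-|t-t_p|\}$ lies in $\Omega$. On its hypotenuse $|t-t_1|\le4R$, so every point of the hypotenuse is within $|P|$ of $K$. In the original units its height is between $R^{-\gamma-1}=\eta^{100(\gamma+1)}$ and $\delta_0$. By Theorem~\ref{thm:flat} the triangle is not $\eta$-flat. Hence $|P|>\eta H\ge\eta g$.
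\end{proof}

\subsection{A cover by three intervals}

Define sets of cells $Z_n$ and $S_n$ inductively. Let $Z_0=\{-R,2R\}$ and $S_n=B_n\setminus Z_{n-1}$. Let $Z_n$ consist of
\begin{itemize}
\item all cells within distance $1$ of $Z_{n-1}$, and
\item for each run $P$ of $S_n$, all cells within distance $|P|/\eta$ of $P$.
\end{itemize}
Then $B_n\subset Z_n$, and the sets $S_n$ are pairwise disjoint.

\begin{lemma}\label{lem:fresh}
We have $\sum_{n\le n_*}|S_n|\ge\eta R/6$.
\end{lemma}

\begin{proof}
Every interior run of $Z_n$ contains an interior run of $Z_{n-1}$ or a run of $S_n$. By induction it therefore contains a cell of $B_n$, and hence an interior run of $B_n$. We claim that $Z_n$ has at most one interior run.

If every interior run of $Z_n$ meets $Z_{n-1}$, the claim follows by induction. Otherwise let $W$ be an interior run of $Z_n$ that is disjoint from $Z_{n-1}$. Any run $P$ of $B_n$ in $W$ is also a run of $S_n$. By Lemma~\ref{lem:gap}, the cells added around $P$ fill the gap to the next interior run of $B_n$ on either side, if there is one. That run thus lies in $W$ as well. Repeating the argument, we find that $W$ contains all interior runs of $B_n$. So $Z_n$ has no other interior run, which proves the claim.

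It follows that $|Z_n|\le|Z_{n-1}|+4+3|S_n|/\eta$. The set $Z_{n_*}$ has at most three runs and contains $-R$, $0$, $R$ and $2R$. Two of these cells lie in the same run, so $|Z_{n_*}|\ge R$. Since $2+4n_*\le R/2$, the lemma follows.
\end{proof}

\subsection{From cells to tips}

Let $i\in S_n$, and let $z\in K$ be a point over the cell $i$ with time coordinate in $[t_0,s_n]$. We claim that a point $(t,h)\in\Pi$ of $\overline{\cC(z,e,1/(4A))}$ lies in $\Omega$ if its longitudinal distance $\sigma$ from $z$ is at least $4A$.

Put $\ell=\lfloor1+\sigma/(4A)\rfloor$. Then $h$ is within $\frac12$ of an integer $i'$ with $|i'-i|\le\ell$. Also $\sigma\ge(\ell+2)A$, so
\[
t\le t_0+(n-2-\ell)A .
\]
Suppose first that $t\ge t_0$. Then $\ell\le n-2$ and $t\le s_{n-1-\ell}$. The set $Z_{n-1}$ contains all cells within distance $\ell$ of $Z_{n-1-\ell}$, and $i\notin Z_{n-1}$. So $i'$ is a cell outside $Z_{n-1-\ell}$, hence outside $B_{n-1-\ell}$. Therefore $(t,h)\in\Omega$.

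If $t<t_0$, then
\[
|h|\le2R+\frac12+\frac{n_*}4+\frac{t_0-t}{4A}<3R+\theta(t_0-t)=\theta(t_a-t),
\]
and the point lies in the cone of $a$. This proves the claim.

Since $1/(4A)=\theta/400$, Lemma~\ref{lem:extreme} gives an $(e,\theta/400)$-tip within longitudinal distance $4A$ of $z$. Its lateral coordinate is within $3/2$ of $i$. Use every fifth cell of $\bigcup_nS_n$. By Lemma~\ref{lem:fresh} we get at least $\eta R/30\ge R^{0.98}$ tips, and they are $1$-separated. They lie within distance $10R/\theta$, and lateral distance $3R$, of $a$. Returning to the original units, we obtain Lemma~\ref{lem:onestep}.

\subsection{Iteration}

Order the tips of Lemma~\ref{lem:onestep} laterally. They span at most $6w$, so at least $R^{0.98}/2$ of the pairs of consecutive tips have width $w'\le20wR^{-0.98}$. The tips are $w/R$-separated. We can therefore select at least $R^{0.9}$ of these pairs whose first points are $wR^{-0.95}$-separated. This proves Theorem~\ref{thm:branch} for $j=1$.

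Each selected pair satisfies the assumptions of the theorem with $\theta/400$, $\gamma+1$ and $d/2$ in place of $\theta$, $\gamma$ and $d$. Apply the case $j-1$ to it. The resulting pairs stay within lateral distance $4w'\le80wR^{-0.98}$ of its first point. So the families arising from different selected pairs are at lateral distance more than $w/R$ from each other. Finally, $3w+4w'\le4w$ and $10w/\theta+8000w'/\theta\le20w/\theta$. Theorem~\ref{thm:branch} follows by induction on $j$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

We construct two very small pairs on opposite sides of a disc and on a common axis. We then multiply both.

Place the origin in $\Omega$, let $4d$ be its distance to $K$, and choose the axes so that $p=(4d,0)\in K$. Let $R$ be a large integer. Constants below do not depend on $R$.

\subsection{Two pairs on the right}

The point $p$ is a $((-1,0),1/25)$-tip for $\Pi_+$. A step of size $R^{-10}$ gives a pair of width between $R^{-11}$ and $2R^{-10}$, with a direction $e$ within $1/100$ of $(-1,0)$. Regard it as a pair of $(e,R^{-3})$-tips and apply Theorem~\ref{thm:branch} with $j=40$.

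Among the resulting pairs, let $(a_1,b_1)$ and $(a_2,b_2)$ be those whose first points have the smallest and the largest lateral coordinate. All four points are $(e,R^{-4})$-tips for $\Pi_+$ and lie within $CR^{-7}$ of $p$. The two widths lie in $[R^{-51},R^{-45}]$. The lateral distance from $a_1$ to $a_2$ lies in $[R^{-16},CR^{-10}]$. By \eqref{eq:pair}, rotating $e$ through an angle $O(R^{-6})$ changes these three lateral distances by factors $1+O(R^{-2})$.

\subsection{A pair on the left}

Let $S$ be the segment perpendicular to $e$ with centre $a_1$ and half-length $R^{-6}$. Consider the closed triangle with base $S$ and vertex $a_1+2\diam(\Omega)e\in K$. Its part in $\{|x_1|\le3d\}$ lies in $\DD(0,4d)\subset\Omega$. So its intersection with $K\cap\Pi_-$ is a nonempty compact subset of $\{x_1<-3d\}$. Let $p'$ be a point of this set with $p'\cdot e$ minimal. The open triangle with base $S$ and vertex $p'$ does not meet $K\cap\Pi_-$.

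Let $e_i=(p'-a_i)/|p'-a_i|$ for $i=1,2$. Both vectors make an angle $O(R^{-6})$ with $e$. The lines from $p'$ through $a_1$ and $a_2$ cross $S$ within $CR^{-7}$ of its centre. Hence $p'$ is a $(-e_i,cR^{-6})$-tip for $\Pi_-$ for both values of $i$. The angle $\tau$ between $e_1$ and $e_2$ lies in $[R^{-17},R^{-9}]$.

Apply Lemma~\ref{lem:tilt} at $p'$ with $s=R^{-45}$. For one value of $i$ we obtain a pair $(p',q')$ of $(-e_i,R^{-35})$-tips for $\Pi_-$. For the same $i$, $(a_i,b_i)$ is a pair of $(e_i,R^{-35})$-tips for $\Pi_+$. With respect to $e_i$, both widths lie in $[R^{-63},R^{-44}]$, and the points $a_i$ and $p'$ have the same lateral coordinate.

\subsection{The contradiction}

Let $N$ be the constant in Theorem~\ref{thm:facing}, and fix $j$ with $0.8j>36N+63$. Apply Theorem~\ref{thm:branch} with this $j$ to $(a_i,b_i)$ and to $(p',q')$. Let $Y$ and $Y'$ be the two sets of first points.

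For large $R$, each set has at least $R^{0.9j}$ points, is $R^{-63-j}$-separated, and consists of tips of aperture $R^{-36}$. All lateral coordinates lie in an interval of length $8R^{-44}\le R^{-36}d/10$. So $Y$ and $Y'$ face each other, with $\theta=R^{-36}$, $w=R^{-63-j}$ and $\Lambda=1+\diam(\Omega)/d$. Theorem~\ref{thm:facing} gives
\[
R^{1.8j}\le C\,R^{36N+63+j}\log^{2m+4}R .
\]
This fails for large $R$. Hence \eqref{eq:H} is impossible, and Theorem~\ref{thm:main} is proved. \qed

\section{Other scenarios}\label{sec:other}

\subsection{Infinitely many holes}

We do not prove \eqref{eq:conj} for infinitely connected domains. Finite connectivity is used in two ways. First, every point of $K$ lies in a continuum of definite size; this enters Lemmas~\ref{lem:bridge}, \ref{lem:tilt} and \ref{lem:gap}. Second, a fixed proportion of the tips lies on one component, as Lemma~\ref{lem:signs} requires. The second use is the more serious one. If the visible boundary is totally disconnected, a single nodal line can weave through it, and sign changes of the flux need not create nodal domains.

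\subsection{Closed surfaces and higher dimensions}

Our argument needs a boundary, and Lemma~\ref{lem:signs} needs the topology of the plane. The situation in higher dimensions is different: Jung and Zelditch \cite{JZ3} found closed three-manifolds on which a density-one sequence of eigenfunctions has exactly two nodal domains.

\section{Discussion}

On a quantum graph, the topology of the graph forces the nodal count of every generic eigenfunction to grow. In the plane no such statement holds, and by Stern's examples the upper limit in Theorem~\ref{thm:main} cannot be replaced by a limit. What we use instead is a property of the whole basis. A wave leaving one piece of boundary reaches a facing piece, so the fluxes through the two pieces are correlated (Lemma~\ref{lem:lower}). A basis with few boundary sign changes cannot carry that much correlation (Lemma~\ref{lem:upper}).

We do not expect the rate in Theorem~\ref{thm:main} to be sharp. The final inequality of Section~\ref{sec:final} fails by a power of $R$. The logarithm comes from Section~\ref{sec:flat}, where we find only $\log^M(1/\eta)$ tips near the vertex of a flat triangle. We conjecture that $\limsup_n\nu_n/n^c=\infty$ for some absolute $c>0$ and all bounded, finitely connected planar domains.

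\appendix

\section{Quoted results}

The first part of the following theorem is Royen's Gaussian correlation inequality \cite{Ro}. It passes from finite dimensions to paths by sampling at finitely many times. The second part follows from the Cameron--Martin formula and Jensen's inequality.

\begin{theorem}\label{thm:gauss}
Let $\xi$ be a planar Brownian motion from $0$, or a Brownian bridge from $0$ to $0$, with generator $\Delta$. Let $\mathcal S_1,\mathcal S_2,\dots$ be sets of paths of the form $\{|\xi_t|\le f(t)\text{ for all }t\in I\}$, where $I$ is an interval and $f$ is continuous.
\begin{enumerate}
\item $\PP\big(\xi\in\bigcap_i\mathcal S_i\big)\ge\prod_i\PP(\xi\in\mathcal S_i)$.
\item If $\xi$ is a bridge on $[0,T]$ and $\phi\in H^1_0((0,T);\R^2)$, then
\[
\PP(\xi-\phi\in\mathcal S_1)\ge\exp\Big(-\frac14\int_0^T|\phi'|^2\Big)\,\PP(\xi\in\mathcal S_1).
\]
\end{enumerate}
\end{theorem}

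The last fact is classical, and we include its short proof.

\begin{lemma}\label{lem:laplace}
Let $g$ be continuous on $[0,\infty)$ with $|g(t)|\le Ct$, and let $L>0$. If $\int_0^\infty e^{-\kappa t}g(t)\,dt=O(e^{-\kappa L})$ as $\kappa\to+\infty$, then $g=0$ on $[0,L]$.
\end{lemma}

\begin{proof}
The entire function $\int_0^Le^{\kappa(L-t)}g(t)\,dt$ has exponential type. It is bounded on the closed left half-plane and on the positive real axis. By the Phragm\'en--Lindel\"of principle it is bounded, hence constant. It tends to $0$ as $\kappa\to-\infty$, so it vanishes identically.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBRS} R.~Band, G.~Berkolaiko, H.~Raz and U.~Smilansky, \emph{On the connection between the number of nodal domains on quantum graphs and the stability of graph partitions}, arXiv:1103.1423.

\bibitem{BH} P.~B\'erard and B.~Helffer, \emph{Dirichlet eigenfunctions of the square membrane: Courant's property, and A.~Stern's and \AA.~Pleijel's analyses}, in Analysis and Geometry, Springer, 2015.

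\bibitem{BGS} G.~Blum, S.~Gnutzmann and U.~Smilansky, \emph{Nodal domains statistics: a criterion for quantum chaos}, Phys. Rev. Lett. 88 (2002).

\bibitem{CS} T.~Coulhon and A.~Sikora, \emph{Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem}, Proc. London Math. Soc. 96 (2008).

\bibitem{GRS} A.~Ghosh, A.~Reznikov and P.~Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).

\bibitem{He} H.~Hezari, \emph{Quantum ergodicity and $L^p$ norms of restrictions of eigenfunctions}, Comm. Math. Phys. 357 (2018).

\bibitem{JJ} S.~U.~Jang and J.~Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).

\bibitem{JZ1} J.~Jung and S.~Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom. 102 (2016).

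\bibitem{JZ2} J.~Jung and S.~Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. 364 (2016).

\bibitem{JZ3} J.~Jung and S.~Zelditch, \emph{Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds}, Ann. Inst. Fourier 70 (2020).

\bibitem{Le} H.~Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations 2 (1977).

\bibitem{ON} T.~C.~O'Neil, \emph{The Hausdorff dimension of the visible sets of connected compact sets}, arXiv:math/0310145.

\bibitem{Or} T.~Orponen, \emph{Planar sets with large visible parts}, arXiv:2606.29839.

\bibitem{Pl} \AA.~Pleijel, \emph{Remarks on Courant's nodal line theorem}, Comm. Pure Appl. Math. 9 (1956).

\bibitem{Ro} T.~Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. 48 (2014).

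\bibitem{TZ} J.~A.~Toth and S.~Zelditch, \emph{Counting nodal lines which touch the boundary of an analytic domain}, J. Differential Geom. 81 (2009).

\bibitem{Ze} P.~Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.

\end{thebibliography}

\end{document}
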